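\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\mun}{\mu_{\mathrm{norm}}}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\SN}{\mathbb S_N}

\begin{document}

\title{The limit of the minimum condition number of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The smallest Shub--Smale condition number $\alpha_N$ of a univariate polynomial of degree $N$ is known to have order $\sqrt N$. We prove that
\[
\lim_{N\to\infty}\frac{\alpha_N}{\sqrt N}=\frac{4\sqrt2\,\pi^{5/2}}{3^{3/4}\,\Gamma(1/3)^{9/2}}=0.514963\ldots
\]
and that the zeros of every asymptotically optimal sequence are, with $o(N)$ exceptions, locally arranged as a triangular lattice. The lower bound is a crystallization theorem for a functional that is not a pair energy. We prove it by comparing each Delaunay triangle of the zeros with the equilateral one.
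\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the main problem}
Let $P(z)=\sum_{i=0}^Na_iz^i$ be a complex polynomial of degree $N$, with Bombieri--Weyl norm $\|P\|^2=\sum_i\binom Ni^{-1}|a_i|^2$. Shub and Smale \cite{SS} measure the sensitivity of its zeros by
\[
\mun(P,z)=\frac{\sqrt N\,\|P\|\,(1+|z|^2)^{N/2-1}}{|P'(z)|},\qquad \mun(P)=\max_{P(z)=0}\mun(P,z).
\]
They asked for explicit polynomials with $\mun(P)\le N$. These were found by Beltr\'an, Etayo, Marzo and Ortega-Cerd\`a \cite{BEMO}, who also showed that
\[
\alpha_N=\inf\{\mun(P):\deg P=N\}
\]
has order $\sqrt N$. Beltr\'an and Lizarte \cite[Problem 1.2]{BL} then asked for the asymptotic behaviour of $\alpha_N$. Their construction and a lower bound of Etayo \cite{Et} place $\liminf\alpha_N/\sqrt N$ between $0.454$ and $5.648$. This leaves the following question.

\begin{problem}\label{prob}
Does $\alpha_N/\sqrt N$ converge? If so, what is the limit, and how are the zeros of the optimal polynomials arranged?
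\end{problem}

\subsection{Main results}
We answer all three parts of Problem \ref{prob}. Put
\[
\Theta=\frac{3\sqrt3\,\Gamma(1/3)^9}{32\pi^5}=3.77091\ldots,\qquad a=\sqrt{2/\sqrt3}.
\]

\begin{theorem}[Main result]\label{th:main}
$\displaystyle\lim_{N\to\infty}\alpha_N/\sqrt N=\Theta^{-1/2}=0.514963\ldots$
\end{theorem}

Let $\SN\subset\mathbb R^3$ be the round sphere of area $N$. We regard zeros as points of $\SN$ through the stereographic projection, and measure distances in $\mathbb R^3$.

\begin{theorem}\label{th:cryst}
Suppose that $\deg P_N=N$ and $\mun(P_N)/\sqrt N\to\Theta^{-1/2}$, and let $\varepsilon>0$. Then all but $o(N)$ zeros $p$ of $P_N$ have exactly six other zeros within distance $3a/2$. These lie within $\varepsilon$ of the vertices of a regular hexagon of side $a$ centered at $p$.
\end{theorem}

\subsection{Relation to the logarithmic energy and to earlier work}
Let $C_{\log}$ be the coefficient of $N$ in the minimal logarithmic energy of $N$ points on the sphere \cite{BS}. Jensen's inequality gives $\liminf\alpha_N/\sqrt N\ge e^{C_{\log}}/2$, see \cite{Et}. The conjectured value of $C_{\log}$ was recently established in \cite{OA}, and with it this bound becomes $0.4729\ldots$

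That argument loses because it replaces the $L^2$ mean of $|P|$ on the sphere by its geometric mean. The ratio of these means is not a sum over pairs of zeros. It belongs to the zero packing problems of Hedenmalm \cite{He}; see also \cite{HX}. Abrikosov's ratio of the $L^4$ and $L^2$ means can be reduced to a pair energy \cite{DS}, but we know of no such reduction here.

Our proof does not use the theorem of \cite{OA}, but it borrows several ideas.
\begin{itemize}
\item Smearing the charges goes back to Onsager and to Lieb and Narnhofer \cite{LN}.
\item Combining Euler's formula with a multiplier for the area is Fejes T\'oth's method \cite{FT}.
\item For the Coulomb energy, \cite{OA} glues a trial potential from local pieces and completes a square. There the pieces are Voronoi sectors, and the final inequality is checked by interval arithmetic.
\item The upper bound relies on the transversality theory of Donaldson \cite{Do} and Auroux \cite{Au}.
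\end{itemize}
For rigidity of the Coulomb energy, in the spirit of Theorem \ref{th:cryst}, see \cite{MS}.

We do not obtain a closed formula for polynomials that attain the limit, and we do not determine the optimal constant in the multiterm Bombieri inequality of \cite{Et}.

\subsection{A formula for the condition number and idea of the proof}
Let $p_1,\dots,p_N\in\SN$ be the zeros of $P$, assumed simple. Put $t_i(p)=\pi|p-p_i|^2$, which is the area of the cap about $p_i$ whose boundary passes through $p$. Define
\[
F=\sum_i\log t_i+\text{const},\qquad \int_{\SN}e^F=N,\qquad Y_i=\lim_{p\to p_i}(F-\log t_i).
\]
Then $\Delta F=4\pi(\sum_i\delta_{p_i}-1)$, and the formula of \cite[Prop.~2]{SS} becomes
\begin{equation}\label{eq:mu}
\mun(P,z_i)^2=(N+1)e^{-Y_i}.
\end{equation}
So we must show that the largest possible value of $\min_iY_i$ tends to $\log\Theta$. The lower bound for $\alpha_N$ has three steps.
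\begin{enumerate}
\item[(A)] We rewrite $\int e^F$ in terms of the $Y_i$, a short range pair energy and two nonnegative remainders. For the triangular lattice both remainders are of order $10^{-4}$ per point.
\item[(B)] We transplant the dual variables of the lattice to the Delaunay triangles by affine maps. This bounds the remainders from below, with equality for equilateral triangles.
\item[(C)] We show that a distorted triangle gains more in the pair energy than it loses in (B).
\end{enumerate}

\subsection*{Organization of the paper}
Section \ref{sec:lattice} describes the lattice and the auxiliary functions. Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C} carry out (A), (B) and (C). Section \ref{sec:upper} constructs nearly optimal polynomials, and Section \ref{sec:final} proves the theorems. Two numerical lemmas are proved in the appendix; they only require evaluating elementary functions and classical or rapidly convergent series.

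\section{The triangular lattice and two radial profiles}\label{sec:lattice}

Let $\Lambda=a(\mathbb Z+\tau\mathbb Z)$ with $\tau=e^{i\pi/3}$. It has covolume one. Its nonzero dual vectors $\xi$ satisfy $|\xi|^2=ma^2$ with $m=1,3,4,7,9,\dots$ Write $t_\lambda(z)=\pi|z-\lambda|^2$. With $\sigma_\Lambda$ the Weierstrass function, define
\[
e^{F_\triangle}=\pi\Theta\,|\sigma_\Lambda(z)|^2e^{-\pi|z|^2}=3^{1/4}\,|\vartheta_1(\pi z/a,\tau)|^2e^{-2\pi(\operatorname{Im}z)^2}.
\]
This function is $\Lambda$-periodic. It has mean $1$ and Fourier coefficients $(-1)^me^{-\pi m/\sqrt3}$. The mean of $F_\triangle$ is $\log(\sqrt3\,\Gamma(1/3)^3/4\pi^2)=-0.1701860\ldots$ These facts follow from Jacobi's series and product for $\vartheta_1$, and from the value $3^{1/8}\Gamma(1/3)^{3/2}/2\pi$ of the modulus of Dedekind's function at $\tau$.

The first profile approximates $F_\triangle$ near a zero. Let $t_0=3/4$ and
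\[
v(t)=\bigl(\log(t/t_0)+t_0-t\bigr)\mathbf 1_{t<t_0},\qquad K=\Bigl(1-\int_0^{t_0}(1-e^v)\,dt\Bigr)^{-1}=1.352569\ldots
\]
We also set $w=\log(\Theta t_0e^{-t_0}/K)=-0.012369\ldots$ and $u_s=4t_0/\pi a^2=0.82699\ldots$

The second profile smears the charges. Let $R=5.78/(2\pi a)=0.85607\ldots$, $t_*=\pi R^2$ and
\[
Z(t)=(1-t/t_*)_+^{5/2},\qquad \eta=-Z',\qquad g(t)=-\int_t^\infty Z(s)\frac{ds}s .
\]
Then $\eta$ is convex with integral $1$, and $\Delta g(t_\lambda)=4\pi(\delta_\lambda-\eta(t_\lambda))$. Define the pair potential
\[
V(|\lambda-\lambda'|)=-g(t_{\lambda'}(\lambda))-\int_{\mathbb C}g(t_\lambda)\eta(t_{\lambda'})\ \ge0 ,\qquad \lambda,\lambda'\in\mathbb C.
\]
It vanishes beyond $2R<\sqrt3a$. Moreover $\frac r2V'(r)=-Q(r)$, where $Q(r)$ is the mass of the planar convolution $\eta*\eta$ outside the disc of radius $r$. We normalize by setting
\[
e_0=KQ(a),\qquad \cV(u)=V(a\sqrt u)/Q(a).
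\]
Finally, let
\[
L(u)=\frac{\mathbf 1_{u<u_s}}{Q(a)}\int_{t_0u/u_s}^{t_0}\bigl(e^v-1-v+0.0124(1-e^v)\bigr)dt,\qquad
\widetilde\cV=\cV-L-0.022\cdot\mathbf 1_{u<u_s},
\]
and
\[
f(x)=x^2(1-2x)\quad(x\ge0),\qquad f(-n)=n^2(1.287+3.26n+3.4n^2)\quad(n\ge0).
\]

\begin{lemma}\label{lem:pair}
We have $e_0\ge0.0702$, $\cV(1)\le0.206$ and $\widetilde\cV\ge0$. If $u\le0.35$, then $\widetilde\cV(u)\ge\cV(1)+3.74$. If $u\ge0.35$ and $\bar x=\min(u,1.4)-1$, then
\begin{equation}\label{eq:edge}
\widetilde\cV(u)\ge\cV(1)-\bar x+\bar x^2+f(\bar x)-0.022\cdot\mathbf 1_{u<u_s}.
\end{equation}
The right side of \eqref{eq:edge} is negative for $u\ge1.4$.
\end{lemma}

We attach the following periodic functions to the lattice:
\begin{gather*}
\rho_\triangle=Ke^{\sum_\lambda v(t_\lambda)},\qquad W_\triangle=F_\triangle-\log\rho_\triangle,\qquad H_\triangle=F_\triangle-\sum_\lambda g(t_\lambda),\\
\chi=e^{F_\triangle}-\rho_\triangle,\qquad D_\triangle=\rho_\triangle(e^{W_\triangle}-1-W_\triangle).
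\end{gather*}
By the choice of $K$, $\chi$ has mean zero. Let $\psi$ and $\phi$ be the periodic functions of mean zero with
\begin{equation}\label{eq:EL}
\Delta\psi=\chi,\qquad \nabla\phi=\nabla\psi-\frac K{2\pi}\nabla H_\triangle,
\end{equation}
and let $\phi_+=\phi+0.002$. All these functions are invariant under every symmetry of $\Lambda$.

Let $T_0$ be an equilateral triangle of $\Lambda$, with vertices $\lambda_1,\lambda_2,\lambda_3$ and area $1/2$. On $T_0$ we write $t_k=t_{\lambda_k}$. Since $R<\sqrt3a/2$, only these three points contribute to the sums above on $T_0$. Put $\omega=g-v$ and
\begin{gather*}
D_0=\int_{T_0}D_\triangle,\qquad A_\phi=\frac\pi K\int_{T_0}|\nabla\phi|^2,\qquad A_\psi=\frac\pi K\int_{T_0}|\nabla\psi|^2,\\
b_0=4\pi\int_{T_0}\phi_+\sum_k\eta(t_k),\qquad b_1=-4\pi\int_{T_0}\phi_+\sum_kt_k\eta'(t_k).
\end{gather*}

\begin{lemma}\label{lem:lattice}
The following bounds hold.
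\begin{enumerate}
\item $|\chi|\le0.0835\rho_\triangle\le0.113$, $\ \chi^2\le2.12\rho_\triangle D_\triangle$, $\ D_\triangle\le0.005$ and $D_0\le1.5\cdot10^{-4}$.
\item $\phi_+\ge1.5\cdot10^{-4}$, $\ \max(b_0,b_1)\le0.183e_0$ and $|b_0-b_1|\le0.006e_0$.
\item $A_\phi\le5.5\cdot10^{-5}$ and $A_\psi\le8\cdot10^{-6}$.
\item $\frac12\int t^2|\omega''|\le0.423$, $\ \frac12\int t^2|v''|\le0.469$ and $\bigl|\int_{T_0}\chi\sum_kt_k\omega'(t_k)\bigr|\le0.00603$.
\end{enumerate}
\end{lemma}

\section{The condition number as an energy}\label{sec:A}

On $\SN$ we have $\Delta h(t_i)=4\pi(t(1-t/N)h')'(t_i)$. Let $g_N$ vanish for $t\ge t_*$ and satisfy $t(1-t/N)g_N'=Z$. Then $\Delta g_N(t_i)=4\pi(\delta_{p_i}-\eta(t_i))$ and $g\ge g_N=(1+O(1/N))g$. Put
\[
H=F-\sum_ig_N(t_i),\qquad V_{ij}=-g_N(t_j(p_i))-\int g_N(t_i)\eta(t_j).
\]
Then $V_{ij}\ge0$, and $V_{ij}\ge V(|p_i-p_j|)-o(1)$ uniformly. Also
\begin{equation}\label{eq:H}
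\Delta H=4\pi\Bigl(\sum_i\eta(t_i)-1\Bigr).
\end{equation}

Let $\ell_i$ be the distance from $p_i$ to the nearest other zero, and put $\tau_i=\min(t_0,\pi\ell_i^2/4)$. We call $p_i$ \emph{crowded} if $\tau_i<t_0$, that is, if $\ell_i^2<u_sa^2$. The caps $\{t_i<\tau_i\}$ are disjoint. Let $\rho=Ke^{v(t_i)}$ on the $i$-th cap and $\rho=K$ elsewhere. Set $W=F-\log\rho$, $D=\rho(e^W-1-W)\ge0$, and
\[
\cF=K\sum_{i\ne j}V_{ij}-e_0\sum_iL(\ell_i^2/a^2)+\frac K{4\pi}\int|\nabla H|^2+\int D .
\]
The value per point of this energy for the lattice is
\[
\cF_\triangle=6e_0\cV(1)+\frac K{2\pi}\int_{T_0}|\nabla H_\triangle|^2+2D_0 .
\]

\begin{prop}\label{prop:A}
There are weights $\theta_i\in[1,K]$ such that, uniformly in $P$,
\[
\sum_i\theta_i(Y_i-\log\Theta)+\cF\le N\cF_\triangle+o(N).
\]
\end{prop}

\begin{proof}
By \eqref{eq:H} and Green's formula,
\begin{gather*}
\frac1{4\pi}\int|\nabla H|^2=\int H-\sum_i\int H\eta(t_i),\\
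\int H\eta(t_i)=H(p_i)-\int g_N(t_i)\Bigl(\sum_j\eta(t_j)-1\Bigr).
\end{gather*}
Hence, for an absolute constant $c$,
\begin{equation}\label{eq:meanF}
\int F=\sum_iY_i+\sum_{i\ne j}V_{ij}+\frac1{4\pi}\int|\nabla H|^2+cN+o(N).
\end{equation}

Next, $e^F=\rho(1+W)+D$. The $i$-th cap contains no other zero. So for $t<\tau_i$ the mean of $F$ on the circle $\{t_i=t\}$ is $Y_i+\log t-t+o(1)$, and the mean of $W$ is $w+Y_i-\log\Theta+o(1)$. Therefore
\begin{multline*}
N=\int e^F=K\int F+NK(1-\log K)+\int D\\
+K\sum_i\int_0^{\tau_i}\bigl(e^v-1-v-(1-e^v)(w+Y_i-\log\Theta)\bigr)dt+o(N).
\end{multline*}
Insert \eqref{eq:meanF}. The coefficient of $Y_i-\log\Theta$ is $\theta_i=K-K\int_0^{\tau_i}(1-e^v)\in[1,K]$. In the rest of the $i$-th term, replacing $\tau_i$ by $t_0$ adds at most $e_0L(\ell_i^2/a^2)$. Thus
\[
N\ge\sum_i\theta_i(Y_i-\log\Theta)+\cF+c'N-o(N)
\]
for an absolute constant $c'$. On $\mathbb C/\Lambda$ the same computation has no error terms, and $Y=\log\Theta$. It gives $1=\cF_\triangle+c'$.
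\end{proof}

\section{Comparison of each triangle with the equilateral one}\label{sec:B}

\subsection{The triangulation}
Choose a maximal set of zeros with mutual distances at least $a\sqrt{0.35}$. We call the other zeros \emph{removed}. Each of them has a chosen zero, its \emph{partner}, at distance less than $a\sqrt{0.35}$. Then add \emph{virtual} points one by one, each at distance at least $a\sqrt{1.4}$ from all the points chosen so far, until this is no longer possible.

Let $N_r$, $N_v$ and $N_c$ be the numbers of removed, virtual and crowded points. Triangulate the boundary of the convex hull of the chosen points. This Delaunay triangulation has $2(N-N_r+N_v)-4=O(N)$ faces. Their circumradii are at most $a\sqrt{1.4}$, so all their angles satisfy $\sin\alpha\ge1/4$.

The radial projection of a face onto $\SN$ is $(1+O(1/N))$-bi-Lipschitz, and we identify each face with its projection. This changes the explicit integrals below by a uniform $o(1)$ per face, which we omit until Section \ref{sec:final}.

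Let a face $T$ have squared sides $a^2u_1\ge a^2u_2\ge a^2u_3$, opposite angles $\alpha_k$, and area $J/2$. Put
\begin{gather*}
x_k=u_k-1,\qquad x=\tfrac13\sum x_k,\qquad y=1+x,\qquad c_k=\sqrt3\cot\alpha_k=\frac{3y-2u_k}J,\\
\delta=y+\frac1J-2,\qquad \bar u_k=\min(u_k,1.4),\qquad \bar J=\tfrac13\sum\bar u_kc_k .
\end{gather*}
Then $J=\frac13\sum u_kc_k\le y$, and Heron's formula reads
\begin{equation}\label{eq:heron}
J^2=1+2x+3x^2-\tfrac23\sum x_k^2 .
\end{equation}
Since $J\delta=(J-1)^2+J(y-J)$ and $J(y-J)\le\frac12(y^2-J^2)$, we get
\begin{equation}\label{eq:delta}
y-J\le\delta,\qquad J\delta\le\tfrac13\sum x_k^2+(1-J)_+^2 .
\end{equation}
The bound on the angles gives $y/J=\frac13\sum c_k\le5$. By the Delaunay property, the two angles opposite to an edge add up to at most $\pi+o(1)$. So the two numbers $c_k$ of an edge have sum at least $-o(1)$. Summing over the edges,
\begin{equation}\label{eq:area}
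\sum_T\bar J\le\sum_TJ+o(N)\le2N+o(N).
\end{equation}

We call $T$ \emph{regular} if $u_s\le u_k\le1.25$ for all $k$. We call it \emph{active} if moreover none of its vertices is crowded. The function $J(u_1,u_2,u_3)$ is concave, being the square root of a Lorentzian form. Checking the corners of the cube $[u_s,1.25]^3$ shows that regular faces have $J\ge u_s$. By \eqref{eq:delta} they also have $\delta\le0.112$.

\subsection{Transplantation}
Let $A$ be the linear part of the affine map from $T_0$ onto $T$. Then $|\det A|=J$ and $\operatorname{tr}A^{\mathsf T}A=2y$. On $T_0$ put $t_k^T(z)=\pi|A(z-\lambda_k)|^2$.

\begin{lemma}\label{lem:breg}
Let $h$ be bounded on $T_0$ and invariant under its symmetries. Let $\varphi(t)$ vanish for $t\ge t_*$, and let $\varphi''$ be a measure with $[\varphi]:=\frac12\int t^2|\varphi''|<\infty$. Then
\[
\int_{T_0}h\sum_k\bigl(\varphi(t_k^T)-\varphi(t_k)\bigr)=(y-1)\int_{T_0}h\sum_kt_k\varphi'(t_k)+r,\qquad |r|\le\tfrac12\|h\|_\infty[\varphi]\,\delta .
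\]
If $h\ge0$ and $\varphi$ is convex, then $r\ge0$.
\end{lemma}

\begin{proof}
The expression $\int h\sum\varphi'(t_k)(t_k^T-t_k)$ is linear in $A^{\mathsf T}A-I$, and is unchanged when this matrix is conjugated by a rotation of order three. So it is a multiple of the trace, and equals the first term on the right. Hence $r=\int_{T_0}h\sum r_k$, where
\[
r_k=\varphi(t_k^T)-\varphi(t_k)-\varphi'(t_k)(t_k^T-t_k).
\]
Splitting $\varphi''$ into its positive and negative parts, we may assume that $\varphi$ is convex. Then $r_k\ge0$ and $[\varphi]=\int\varphi=-\int t\varphi'$. Integrate $r_k$ over the whole infinite sector of $T_0$ at $\lambda_k$. The angles of both $T$ and $T_0$ add up to $\pi$, so the sum of these three integrals is
\[
\tfrac12[\varphi]\bigl(1/J-1+(y-1)\bigr)=\tfrac12[\varphi]\,\delta.\qedhere
\]
\end{proof}

Transport $\phi$ from $T_0$ to every face by its affine map. By the symmetry of $\phi$ the pieces agree on the edges. They define a Lipschitz function $\tilde\phi$ on $\SN$ with integral $o(N)$. Put $\tilde\phi_+=\tilde\phi+0.002$ and
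\[
\cG(T)=\int_T\Bigl(\frac K{4\pi}|\nabla H|^2+\nabla\tilde\phi\cdot\nabla H+D+4\pi\tilde\phi_+\sum_{i=1}^N\eta(t_i)\Bigr).
\]
Testing \eqref{eq:H} against $\tilde\phi$ gives
\begin{equation}\label{eq:split}
\frac K{4\pi}\int|\nabla H|^2+\int D=\sum_T\cG(T)-0.008\pi N+o(N).
\end{equation}
For the lattice, \eqref{eq:EL} gives the corresponding value $\cG_\triangle$, and the same test gives $\cF_\triangle$:
\begin{equation}\label{eq:Gtri}
\cG_\triangle=A_\psi-A_\phi+D_0+b_0,\qquad \cF_\triangle=6e_0\cV(1)+2\cG_\triangle-0.008\pi .
\end{equation}

\begin{prop}\label{prop:B}
There is a constant $\beta$ with $|\beta|\le0.1$ such that
\[
G(T)=\frac{\cG(T)-\cG_\triangle}{e_0}-\beta(\bar J-1)
\]
satisfies the following inequalities.
\begin{enumerate}
\item[(a)] If $T$ is active, then $G\ge-0.78J\delta$.
\item[(b)] For every $T$, $\ G\ge-0.1|\bar J-1|-0.19$.
\item[(c)] If $T$ has no virtual vertex, then
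\[
G\ge-0.1|\bar J-1|-0.2J\delta-0.006|J-\bar J|-0.0023 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let
\[
\beta_1=\int_{T_0}\sum_kt_k\bigl(\chi\,\omega'(t_k)+D_\triangle v'(t_k)\bigr),\qquad \beta=\frac{\beta_1+D_0+b_0-b_1}{e_0}.
\]
Since $0\le tv'\le1$, Lemma \ref{lem:lattice} gives $|\beta_1|\le0.0062$, $|\beta_1+D_0|\le0.091e_0$ and $|\beta|\le0.1$.

\emph{Proof of (b) and (c).} Completing the square in $\nabla H$ bounds the first two terms of $\cG(T)$ from below by $-\frac\pi K\int_T|\nabla\tilde\phi|^2$. This equals $-A_\phi y/J$, because $\int_{T_0}\nabla\phi\otimes\nabla\phi$ is a scalar matrix. The other two terms are nonnegative. With $y/J\le5$ and $D_0+A_\psi\le0.0023e_0$, this proves (b).

If the three vertices are zeros, apply Lemma \ref{lem:breg} with $h=\phi_+$ and $\varphi=\eta$. It shows that they contribute to the last term of $\cG(T)$ at least
\begin{equation}\label{eq:source}
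J\bigl(b_0-b_1(y-1)\bigr)=b_0+(b_0-b_1)(J-1)-b_1J\delta .
\end{equation}
Moreover $y/J-1\le16J\delta$. For $J\ge1/2$ this follows from $J^2(y/J-1)\le J\delta$, and for $J<1/2$ from $J\delta\ge1/4$. Since $b_1+16A_\phi\le0.2e_0$, we obtain (c).

\emph{Proof of (a).} Let $p_j$ be a zero that is not a vertex of $T$. Its squared distance to each vertex is at least $u_sa^2$. Hence it lies outside $T$, at squared distance at least $(u_s-1.25/4)a^2>0.81R^2$. So its cap misses $T$. On $T$ we also have $|g(t_j)|\le0.012\,\eta(t_j)$, because $|g(t)|\le t_*(1-t/t_*)_+^{7/2}/(3.5t)$.

Let $\tilde\chi$ and $\mathbf V$ be the transports to $T$ of $\chi/J$ and $A\nabla\psi/J$. Then $\operatorname{div}\mathbf V=\tilde\chi$. By the reflection symmetry of $\psi$, the field $\mathbf V$ is tangent to the sides. These are Piola transforms, so both facts remain exact on the sphere when its Jacobian is used. Thus $\int_T\tilde\chi=0$ and $\int_T\tilde\chi H=-\int_T\mathbf V\cdot\nabla H$.

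With $\Psi(s)=(1+s)\log(1+s)-s$, Legendre duality gives
\[
D\ge\tilde\chi W-\rho\,\Psi(\tilde\chi/\rho).
\]
We check below that $|\tilde\chi/\rho|<1$. On $T$, the function $W$ is the sum of $H-\log K$, the terms $\omega(t_i)$ of the three vertices, and the terms $g(t_j)$ of the other zeros. Since $|\tilde\chi|\le0.137$, each of those other zeros satisfies $\tilde\chi g(t_j)+4\pi\tilde\phi_+\eta(t_j)\ge0$, so we may discard it.

Now complete the square in $\nabla H$, pull back to $T_0$, and use \eqref{eq:source}:
\begin{multline}\label{eq:dual}
\cG(T)\ge-\frac yJ(A_\phi+A_\psi)+\frac{2\pi}K\int_{T_0}\nabla\phi\cdot\nabla\psi+\int_{T_0}\chi\sum_k\omega(t_k^T)-\int_{T_0}\Phi(q)\\
+b_0+(b_0-b_1)(J-1)-b_1J\delta .
\end{multline}
Here
\[
q=\log J+\sum_k\bigl(v(t_k^T)-v(t_k)\bigr),\qquad \Phi(q)=e^q\rho_\triangle\Psi(s),\qquad s=e^{-q}\chi/\rho_\triangle .
\]
For the lattice every step is an equality, by \eqref{eq:EL}. So the right side of \eqref{eq:dual} equals $\cG_\triangle$ when $A=I$, and it remains to estimate its variation.

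The eigenvalues of $A^{\mathsf T}A$ are $Je^{\pm\kappa}$ with $\cosh\kappa=y/J$. The caps are disjoint, so $\sum_kv(t_k)=v(\min_kt_k)$, and likewise for $t_k^T$. Hence $|q|\le2|\log J|+\kappa$, and
\[
q^2\le6\bigl(\log^2J+\kappa^2/2\bigr)\le6\Bigl(\frac{(J-1)^2}J+\frac yJ-1\Bigr)\le7.3\,\delta .
\]
In particular $|q|\le0.91$ and $|s|\le0.21$. We have $\Phi'(0)=-D_\triangle$. In this range of $q$,
\[
\Phi''(q)=e^q\rho_\triangle\Bigl(\log(1+s)-\frac s{1+s}\Bigr)\le\frac{e^{-q}\chi^2}{2\rho_\triangle(1-|s|)^2}\le4.3\,D_\triangle .
\]
Since $\log J\ge J-1-\delta$, it follows that
\[
\int_{T_0}\bigl(\Phi(0)-\Phi(q)\bigr)\ge D_0(J-1)-17D_0\delta+\int_{T_0}D_\triangle\sum_k\bigl(v(t_k^T)-v(t_k)\bigr).
\]
Apply Lemma \ref{lem:breg} to the pairs $(\chi,\omega)$ and $(D_\triangle,v)$. Their linear terms add up to $\beta_1(y-1)\ge\beta_1(J-1)-|\beta_1|\delta$. We obtain
\[
\cG(T)-\cG_\triangle\ge e_0\beta(J-1)-b_1J\delta-C\delta,
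\]
where
\[
C=\tfrac12(0.113)(0.423)+\tfrac12(0.005)(0.469)+17D_0+\frac{A_\phi+A_\psi}{u_s}+|\beta_1|\le0.034\le0.49e_0 .
\]
Since $\bar J=J\ge u_s$ and $0.183+0.49/u_s<0.78$, this proves (a).
\end{proof}

\section{An inequality for triangles}\label{sec:C}

Put $\bar x_k=\bar u_k-1$ and $\bar x=\frac13\sum\bar x_k$. Let $\nu$ be the number of sides with $u_k<u_s$, and define
\[
E(T)=\sum_k\bigl(-\bar x_k+\bar x_k^2+f(\bar x_k)\bigr)+3(\bar J-1)-0.022\,\nu .
\]

\begin{prop}\label{prop:C}
\[
E+G\ \ge\ \begin{cases}0.1\sum x_k^2&\text{if $T$ is active,}\\ -0.0031&\text{if $T$ is regular,}\\ 10^{-4}&\text{if $T$ is not regular.}\end{cases}
\]
\end{prop}

\begin{proof}
\emph{Step 1: a lower bound for $E$.} Every triple in $[0.35,1.4]^3$ consists of the squared sides of a possibly degenerate triangle. Let $J_0=J(\bar u_1,\bar u_2,\bar u_3)$. The Neuberg--Pedoe inequality \cite{Pe} says that $\Sigma:=3(\bar J-J_0)\ge0$. By \eqref{eq:heron},
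\begin{equation}\label{eq:E}
E=\Sigma+\sum_kf(\bar x_k)+\tfrac92\bar x^2-\tfrac32(J_0-1)^2-0.022\,\nu .
\end{equation}
Let $n_k=\max(-\bar x_k,0)$. Let $h$ be the piecewise linear function with nodes $h(0)=0$, $h(0.4)=0.176$ and $h(0.65)=0.5$. One of the following holds:
\begin{enumerate}
\item[(i)] $J_0\ge1$, and $(J_0-1)^2\le\bar x^2$;
\item[(ii)] $J_0<1\le\bar u_1$, and $(J_0-1)^2\le2\sum h(n_k)^2$;
\item[(iii)] all $\bar u_k<1$, and $(J_0-1)^2\le2.6\,\bar x^2$.
\end{enumerate}
The bound in (i) follows from $J_0\le1+\bar x$. The other two follow from $1-J_0\le h(n_2)+h(n_3)$ and $1-J_0\le0.535\sum n_k$, respectively. Since $J$ is concave, it is enough to check these inequalities when all $\bar u_k\in\{0.35,0.6,1,1.4\}$. The critical values are
\[
J(1,1,0.6)=0.8246\ldots,\qquad J(1,1,0.35)=0.6525\ldots,\qquad J(1.4,0.35,0.35)=0 .
\]
We have $0.44n\le h(n)\le0.77n$, with $h(n)=0.44n$ for $n\le0.4$. So in all three cases $2.3(J_0-1)^2\le\frac92\bar x^2+4.6\sum h(n_k)^2$. With $B(\bar x_k)=f(\bar x_k)-4.6h(n_k)^2$, we get
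\begin{equation}\label{eq:EB}
E\ge\Sigma+0.8(J_0-1)^2+\sum_kB(\bar x_k)-0.022\,\nu .
\end{equation}
The definition of $f$ gives $B(s)\ge0.39s^2$ for $-0.65\le s\le0.25$. It also gives
\begin{equation}\label{eq:Bbounds}
B(s)-\frac{s^2}{15}\ge\begin{cases}0.0296,&-0.65\le s\le u_s-1,\\0,&u_s-1\le s\le0.25,\\0.021,&0.25\le s\le0.4 .\end{cases}
\end{equation}

\emph{Step 2: active faces.} By \eqref{eq:EB}, \eqref{eq:delta} and Proposition \ref{prop:B}(a), we have $E+G\ge(0.39-0.26)\sum x_k^2$.

\emph{Step 3: regular faces.} Here $|J-1|\le|x|+(y-J)\le|x|+1.21J\delta$. So \eqref{eq:E}, \eqref{eq:delta} and Proposition \ref{prop:B}(c) give
\[
E+G\ge\Bigl[\sum_k\bigl(f(x_k)-0.11x_k^2\bigr)+\tfrac92x^2-1.83(J-1)^2\Bigr]-0.1|x|-0.0023 .
\]
We have $\sum x_k^2\ge3x^2$ and $f(x_k)\ge x_k^2/2$, and $f(x_k)\ge1.287x_k^2$ when $x_k\le0$. So the bracket is at least $3.2x^2$ in each of the cases (i)--(iii). Hence $E+G\ge-0.0008-0.0023$.

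\emph{Step 4: faces that are not regular and have $u_1<1.4$.} Now $J=\bar J=J_0$. Use \eqref{eq:EB}, \eqref{eq:delta}, Proposition \ref{prop:B}(c) and
\begin{equation}\label{eq:amgm}
0.1|J_0-1|\le0.5(J_0-1)^2+0.005 .
\end{equation}
They give
\[
E+G\ge\sum_k\bigl(B(x_k)-x_k^2/15\bigr)-0.022\,\nu-0.0073 .
\]
Either $\nu\ge1$ or $x_1>0.25$. By \eqref{eq:Bbounds} the right side is at least $0.0003$.

\emph{Step 5: $u_1\ge1.4>u_2$.} We have $|\bar J-1|\le|J_0-1|+\Sigma/3$. If $\Sigma\ge0.3$, then \eqref{eq:EB}--\eqref{eq:amgm} and Proposition \ref{prop:B}(b) give $E+G\ge0.29-0.005-0.19$.

Assume that $\Sigma<0.3$, and let $z=u_1-1.4$. Then $J-\bar J=zc_1/3$, and \eqref{eq:heron} gives $\bar J^2-J_0^2=z^2(3+c_1^2)/9$. Since $\bar J+J_0\le2.9$,
\[
\tfrac{29}{30}\Sigma\ge\tfrac13z^2+\tfrac19z^2c_1^2 .
\]
On the other hand, $(1-J)_+\le|J_0-1|+z|c_1|/3$. Therefore
\begin{align*}
0.2(1-J)_+^2&\le0.3(J_0-1)^2+\tfrac1{15}z^2c_1^2,\\
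0.006|J-\bar J|&\le0.001+0.001z^2c_1^2,\\
\tfrac1{15}(x_1^2-\bar x_1^2)&=\tfrac1{15}(0.8z+z^2)\le\tfrac13z^2+0.0027 .
\end{align*}
A virtual vertex would force $u_2\ge1.4$, so Proposition \ref{prop:B}(c) applies. With \eqref{eq:delta} and \eqref{eq:EB}--\eqref{eq:amgm} it gives
\[
E+G\ge\sum_k\bigl(B(\bar x_k)-\bar x_k^2/15\bigr)-0.022\,\nu-0.011\ge0.01 .
\]

\emph{Step 6: $u_2\ge1.4$.} Now $J_0^2=\bar u_3(5.6-\bar u_3)/3$ and $\bar x=(0.8+\bar x_3)/3$. By \eqref{eq:E} and Proposition \ref{prop:B}(b),
\[
E+G\ge f(\bar x_3)+\tfrac92\bar x^2-\tfrac32(J_0-1)^2-0.1|J_0-1|-0.126-0.022\,\nu .
\]
If $\bar x_3<-0.4$, then $f(\bar x_3)\ge0.5$ and $|J_0-1|\le0.22$, which is enough. Otherwise $0\le J_0-1\le\bar x$, so the first four terms add up to at least $f(\bar x_3)+3\bar x^2-0.1\bar x$. For $\bar x_3\ge0$ this is at least $0.186$. For $\bar x_3=-n$ it is at least
\[
1.62n^2-0.5n+0.1866+3.26n^3\ge0.148+3.26n^3 .
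\]
Since $\nu=1$ only when $n>0.173$, we get $E+G\ge0.01$.
\end{proof}

\section{Polynomials with asymptotically optimal condition number}\label{sec:upper}

Polynomials of degree at most $N$ are the holomorphic sections of the bundle $\mathcal O(N)$ over $\SN$. In a stereographic coordinate that is isometric at its center, the pointwise norm is $|s|=|s(z)|(1+\pi|z|^2/N)^{-N/2}$. We normalize $|\nabla s|$ so that $|s(p)|\sim|\nabla s(p_i)|\,|p-p_i|$ at a zero. Then
\begin{equation}\label{eq:Ysection}
e^{Y_i}=\frac{N\,|\nabla s(p_i)|^2}{\pi\int|s|^2}.
\end{equation}
We use the following theorem of Donaldson \cite{Do}, in the form given by Auroux \cite[Theorem 2]{Au}, stated in our scaling.

\begin{theorem}\label{th:auroux}
Let $s_N$ be smooth sections of $\mathcal O(N)$ over $\SN$, bounded in $C^2$, with $\|\bar\partial s_N\|_{C^1}=O(N^{-1/2})$. For every $\varepsilon>0$ there are $\gamma>0$ and, for large $N$, sections $s_N'$ with the same two properties, such that $\|s_N'-s_N\|_{C^1}\le\varepsilon$ and $|\nabla s_N'|\ge\gamma$ wherever $|s_N'|\le\gamma$.
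\end{theorem}

Let $\Pi$ be the orthogonal projection onto the holomorphic sections.

\begin{lemma}\label{lem:proj}
If $s_N$ is bounded in $C^2$, so is $\Pi s_N$. If moreover $\bar\partial s_N\to0$ uniformly on every ball of fixed radius about $q_N\in\SN$, then $\Pi s_N-s_N$ and its gradient tend to $0$ at $q_N$.
\end{lemma}

\begin{proof}
The kernel of $\Pi$ at $(p,q)$ has modulus $\frac{N+1}N(1-t/N)^{N/2}\le2e^{-t/2}$, where $t=\pi|p-q|^2$. This and Cauchy's estimates give the first claim. In coordinates centered at $q_N$, every subsequence of $s_N$ has a local $C^1$ limit $h$. It is entire, and $|h|e^{-\pi|z|^2/2}$ is bounded. The limit of $\Pi$ is the Fock projection, which reproduces such functions. By dominated convergence $\Pi s_N$ also tends to $h$, locally uniformly and hence with derivatives.
\end{proof}

\begin{prop}\label{prop:upper}
$\limsup_{N\to\infty}\alpha_N/\sqrt N\le\Theta^{-1/2}$.
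\end{prop}

\begin{proof}
We place a piece of the lattice in each cell of a coarse grid, make the section transverse to zero, and amplify it along the seams.

Project a grid on a cube to cut $\SN$ into cells of diameter $O(N^{1/8})$, whose boundaries have total length $O(N^{7/8})$. Let $\Omega_j$ be the set of points at distance at least $jN^{1/16}$ from these boundaries. The complement of $\Omega_2$ has area $o(N)$.

In each cell let $\theta=\sqrt{\pi\Theta}\,\sigma_\Lambda(z)$, in a coordinate centered in that cell. Since $|z|^4/N\to0$, we have $|\theta|^2=(1+o(1))e^{F_\triangle}$, and $\theta$ is bounded in $C^2$. Multiply $\theta$ by cutoffs that vanish near the boundaries and equal $1$ at distance one from them. Apply $\Pi$, and call the result $s_N$. By Lemma \ref{lem:proj}, it is bounded in $C^2$, and $s_N-\theta\to0$ in $C^1(\Omega_1)$.

Fix a small $\varepsilon>0$, and take $\gamma$ and $s_N'$ from Theorem \ref{th:auroux}. Let $M=\max(1,2\sqrt{\pi\Theta}/\gamma)$. Choose $m_N:\SN\to[1,M]$ equal to $1$ on $\Omega_2$ and to $M$ outside $\Omega_1$, with first and second derivatives $o(1)$. Then $\bar\partial(m_Ns_N')\to0$ uniformly. So $P_N=\Pi(m_Ns_N')$ satisfies $\|P_N-m_Ns_N'\|_{C^1}\to0$. As $M$ is fixed,
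\[
\int|P_N|^2\le\bigl(1+O(\varepsilon)+o(1)\bigr)N .
\]

At a zero of $P_N$ we have $|s_N'|=o(1)$, and so $|\nabla P_N|\ge m_N|\nabla s_N'|-o(1)$. Outside $\Omega_1$ this is at least $M\gamma-o(1)\ge\sqrt{\pi\Theta}$. Inside $\Omega_1$ we have $|\theta|\le\varepsilon+o(1)$. So the zero is within $O(\varepsilon)$ of a lattice point, and $|\nabla P_N|\ge\sqrt{\pi\Theta}-O(\varepsilon)-o(1)$.

After a rotation no zero is at infinity, and $P_N$ has degree $N$. By \eqref{eq:mu} and \eqref{eq:Ysection}, $\limsup\mun(P_N)/\sqrt N\le\Theta^{-1/2}+O(\varepsilon)$. Now let $\varepsilon\to0$.
\end{proof}

\section{Proof of the main results}\label{sec:final}

Let $P$ be any polynomial of degree $N$ with simple zeros. In $\sum_{i\ne j}V_{ij}$ we keep only the following $O(N)$ ordered pairs:
\begin{itemize}
\item the edges of the triangulation that join two zeros, in both orders;
\item each removed zero with its partner, in both orders;
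\item each zero followed by a nearest other zero.
\end{itemize}
For these pairs write $\cV=\widetilde\cV+L+0.022\cdot\mathbf 1_{u<u_s}$. Over the pairs of the third kind, the last two terms add up to $\sum_iL(\ell_i^2/a^2)+0.022N_c$. We bound $\widetilde\cV$ by Lemma \ref{lem:pair}. An edge with a virtual endpoint has $u\ge1.4$, where the right side of \eqref{eq:edge} is negative, so such edges may be included. This gives
\begin{multline*}
\frac K{e_0}\sum_{i\ne j}V_{ij}-\sum_iL(\ell_i^2/a^2)\ge\sum_T\bigl(3\cV(1)+E(T)-3(\bar J-1)\bigr)\\
+0.022N_c+2(\cV(1)+3.74)N_r-o(N).
\end{multline*}
Combine this with \eqref{eq:area}, \eqref{eq:split}, \eqref{eq:Gtri} and the number of faces. We obtain
\begin{multline*}
\frac{\cF-N\cF_\triangle}{e_0}\ge\sum_T(E+G)+0.022N_c\\
+2(\cV(1)+3.74)N_r+2S(N_v-N_r)-o(N),
\end{multline*}
where $S=3\cV(1)+\cG_\triangle/e_0+3-\beta$.

Lemmas \ref{lem:pair} and \ref{lem:lattice} give $2<S\le3\cV(1)+3.29\le\cV(1)+3.71$. So $N_r$ and $N_v$ have positive coefficients. The angles of a regular face exceed $\pi/4$. Hence at most $7N_c$ faces are regular but not active, and $7\cdot0.0031<0.022$. Proposition \ref{prop:C} therefore gives an absolute constant $c>0$ such that $\cF\ge N\cF_\triangle+c\,\mathcal D-o(N)$, where
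\[
\mathcal D=N_r+\#\{T\text{ not active}\}+\sum_{T\text{ active}}\sum_kx_k^2 .
\]
By Proposition \ref{prop:A}, uniformly in $P$,
\begin{equation}\label{eq:final}
\sum_i\theta_i(Y_i-\log\Theta)+c\,\mathcal D\le o(N).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Since $\theta_i\in[1,K]$, inequality \eqref{eq:final} gives $\min_iY_i\le\log\Theta+o(1)$. By \eqref{eq:mu}, $\liminf\alpha_N/\sqrt N\ge\Theta^{-1/2}$. Proposition \ref{prop:upper} is the matching upper bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cryst}]
By \eqref{eq:mu}, all $Y_i\ge\log\Theta-o(1)$. So \eqref{eq:final} gives $\mathcal D=o(N)$. Fix a small $\varepsilon'>0$. All but $o(N)$ faces are active with $\max_k|x_k|\le\varepsilon'$. Only boundedly many vertices lie within distance $3$ of a given face or removed zero. Hence all but $o(N)$ zeros are vertices that have only such faces, and no removed zero, within distance $3$.

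The angles of these faces are $\pi/3+O(\varepsilon')$. So exactly six of them meet at such a vertex and at each of its neighbours. The six neighbours are within $O(\varepsilon')$ of a regular hexagon of side $a$. Every other zero is at distance at least $\sqrt3a-O(\varepsilon')$.
\end{proof}

\appendix
\section{Numerical estimates used in the proofs}

\begin{proof}[Proof of Lemma \ref{lem:pair}]
The density $\eta$ is the planar marginal of the uniform measure on a ball of radius $R$ in $\mathbb R^5$. In units of $2R$, the distance between two independent points of this ball has density proportional to $r^4\int_r^1(1-s^2)^2ds$. The squared planar projection of a random unit vector exceeds $s$ with probability $(1-s)^{3/2}$. Integrating by parts and using $Q(0)=1$, we get
\[
Q(2R\sqrt s)=(1-s)^{11/2}I(s),\qquad I(s)=30\int_0^1\frac{\theta^{5/2}(1-\theta)^2\,d\theta}{\sqrt{s+\theta(1-s)}} .
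\]
The function $I$ is decreasing, and Jensen's inequality gives $I(s)\ge\frac{160}{231}\bigl(\frac{7+6s}{13}\bigr)^{-1/2}$. At $s_1=a^2/4R^2=0.39389\ldots$ this gives $Q(a)\ge0.05197$. Hence $e_0\ge0.0702$.

Let $\gamma=s_1/(1-s_1)=0.64988\ldots$ Since $I$ decreases, for all $x>-1$ we have
\begin{equation}\label{eq:minor}
\cV(1+x)-\cV(1)\ge-\int_0^x\frac{(1-\gamma z)_+^{11/2}}{1+z}\,dz .
\end{equation}
Take $x=1/\gamma$ and use $1/(1+z)\le1-z+z^2$. This gives $\cV(1)\le0.2058$.

The right side of \eqref{eq:minor} has nonnegative sixth derivative on $(-1,1/\gamma)$. So it is at least its Taylor polynomial
\[
-x+2.2871\ldots x^2-3.2669\ldots x^3+3.4409\ldots x^4-3.0746\ldots x^5 .
\]
For $0\le x\le0.4$ this is at least $-x+x^2+f(x)$. That expression equals $-0.208<-\cV(1)$ at $x=0.4$, which settles all $u\ge1$.

For $x=-n\ge-0.65$ the polynomial is at least $n+n^2+f(-n)+3n^5$. So it remains to show that $L(1-n)\le3n^5$. The quotient $|v(t_0(1-n)/u_s)|/n^2$ increases with $n$ and is below $1.02$ at $n=0.65$. Since $e^v-1-v\le v^2/2$, we get $\frac d{dn}L(1-n)\le9.1n^4+0.222n^2$. Thus, for $n\ge1-u_s$,
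\[
L(1-n)\le1.82n^5+0.074\bigl(n^3-(1-u_s)^3\bigr)\le3n^5 .
\]
This proves \eqref{eq:edge}.

Finally, the right side of \eqref{eq:minor} exceeds $3.93$ at $x=-0.65$, and direct integration gives $L(0.35)<0.16$. For $u\le0.35$ we have $-u\cV'(u)\ge(1+0.65\gamma)^{11/2}>6.9$, whereas $-uL'(u)\le\max_tt|v(t)|/Q(a)<5.4$. So $\widetilde\cV(u)\ge\widetilde\cV(0.35)\ge\cV(1)+3.74$. These bounds and $\cV\ge0$ give $\widetilde\cV\ge0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lattice}]
Sums over $m$ run over the nonzero dual vectors. We use the Epstein values $\sum m^{-2}=7.7111\ldots$ and $\sum m^{-3}=6.3758\ldots$ They give $\sum_{m\ge7}m^{-2}<0.67$ and $\sum_{m\ge9}m^{-3}<0.025$.

(1) In the Voronoi cell of $0$, with $t=\pi|z|^2\le\pi a^2/3$,
\[
W_\triangle=w+\bigl(\log(t/t_0)+t_0-t\bigr)\mathbf 1_{t>t_0}-\sum_{j\ge1}\frac{\operatorname{Re}(G_{6j}z^{6j})}{3j}.
\]
The Eisenstein sums satisfy $a^6G_6=5.863\ldots$ and $a^{6j}|G_{6j}|\le6.376$. So the series is at most $2|z/a|^6$ in modulus. The middle term is nonnegative, and its sum with $2|z/a|^6$ increases with $t$. Hence $-0.087\le W_\triangle\le0.0802$, which gives the three pointwise bounds.

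The circular means of $W_\triangle$ equal $w$ for $t<t_0$. Its mean over a period is
\[
\overline W=-0.1701860\ldots-\log K+t_0-t_0^2/2=-0.003442\ldots
\]
Therefore $2D_0=-\int_{\mathbb C/\Lambda}\rho_\triangle W_\triangle=(K-1)w-K\overline W<2.96\cdot10^{-4}$.

(2) and (3). Let $\hat\eta$ and $\hat k$ be the planar Fourier transforms of $\eta$ and of $k=-t\eta'$. Put $\zeta=5.78\sqrt m$, and let $j_2,j_3$ be the spherical Bessel functions. Then
\begin{gather*}
\hat\eta=\frac{15j_2(\zeta)}{\zeta^2},\qquad \hat k=\hat\eta-\frac{15j_3(\zeta)}{2\zeta},\qquad \hat\psi=\frac{-\hat\chi}{4\pi^2a^2m},\qquad \hat\phi=\frac{2K\hat\eta-\hat\chi}{4\pi^2a^2m},\\
\hat\chi=(-1)^me^{-\pi m/\sqrt3}+K\sum_{j\ge0}\frac{(-\pi a^2m)^j}{j!^2}\int_0^{t_0}t^j(1-e^v)\,dt .
\end{gather*}
Each of the first three shells has six vectors. Their coefficients, rounded to the last digit shown, are
\[
\begin{array}{c|rrrr}
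m&\hat\eta&\hat k&\hat\chi&10^5\hat\phi\\ \hline
1&-0.00123&-0.214&-0.00355&0.5\\
3&0.01176&0.041&0.00881&16.8\\
4&0.00667&-0.044&-0.00377&12.0
\end{array}
\]
By (1), $\sum\hat\chi^2\le2.12K\cdot2D_0\le8.61\cdot10^{-4}$. Hence $\sum_{m\ge7}\hat\chi^2\le2.37\cdot10^{-4}$.

The twelve vectors with $m=7$ have $|\hat\eta|<0.00093$, and $\hat\eta^2\le0.0061m^{-3}$ for $m\ge9$. So $\sum_{m\ge7}\hat\eta^2\le1.63\cdot10^{-4}$. It follows that $\sum_{m\ge7}(2K\hat\eta-\hat\chi)^2\le0.05^2$. By the Cauchy--Schwarz inequality,
\[
\sum_{m\ge7}|\hat\phi|\le9\cdot10^{-4}.
\]

The six exponentials of a regular hexagon have sum at least $-3$. So $\phi\ge-0.00185$, which is the bound for $\phi_+$. Next,
\[
b_0=2\pi\Bigl(0.002+\sum\hat\phi\hat\eta\Bigr),\qquad b_1=2\pi\Bigl(0.002+\sum\hat\phi\hat k\Bigr).
\]
For $m\ge7$ we have $|\hat\eta|\le0.005$ and $|\hat k|\le0.04$. Thus $|\sum\hat\phi\hat\eta|\le2.2\cdot10^{-5}$ and $|\sum\hat\phi\hat k|\le4.2\cdot10^{-5}$, which proves (2). Parseval's identity with the same data gives (3).

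(4) The measure $t^2\omega''$ has density $1-Z-t\eta\ge0$ on $(0,t_0)$, an atom at $t_0$, and density $-Z-t\eta$ on $(t_0,t_*)$. These three parts have total variations $0.0454\ldots$, $0.1875$ and $0.6111\ldots$ Also $\frac12\int t^2|v''|=t_0-t_0^2/2$.

We have $t\omega'=t-1+Z\ge-0.0054$ for $t<t_0$, and $t\omega'=Z$ for $t>t_0$. On $T_0$ the two larger $t_k$ are at least $\pi a^2/4$ and $\pi a^2/3$. So
\[
-0.0054\le\sum_kt_k\omega'(t_k)\le Z(t_0)+Z(\pi a^2/4)+Z(\pi a^2/3)<0.815 .
\]
Since $\int_{T_0}\chi=0$ and $\int_{T_0}|\chi|\le\frac12(8.61\cdot10^{-4})^{1/2}$, the last bound follows.
\end{proof}

\end{document}
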